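\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assump}[thm]{Assumption}
\newcommand{\ve}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathbb K}
\newcommand{\X}{\mathfrak X}
\newcommand{\tp}{^{\mathsf T}}
\newcommand{\V}{\mathcal V}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Indecomposable subspaces of $L_p$ with few operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We construct a Banach space with few operators inside the classical space $L_p=L_p[0,1]$. The scalar field $\K$ may be real or complex.

\begin{thm}\label{main}
For every $1<p<2$ there is an infinite dimensional Banach space $\X$ with the following properties.
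\begin{enumerate}
\item $\X$ is a subspace of a space with an unconditional basis, and that space embeds isomorphically into $L_p$.
\item Every bounded linear operator on $\X$ is a scalar multiple of the identity plus a strictly singular operator.
\item $\X$ is indecomposable, that is, it is not the direct sum of two infinite dimensional closed subspaces. It is not isomorphic to any of its proper subspaces.
\item There is a strictly singular operator on $\X$ which is not compact.
\end{enumerate}
\end{thm}

For $1<p<2$ the space $L_p$ embeds into $L_1$. For $2\le p<\infty$, every infinite dimensional subspace of $L_p$ contains a complemented copy of $\ell_p$ or $\ell_2$, by the theorem of Kadec and Pe\l czy\'nski \cite{KP}. We therefore obtain the exact range of exponents.

\begin{cor}
Let $1\le p<\infty$. Then $L_p$ has an infinite dimensional indecomposable subspace if and only if $p<2$.
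\end{cor}

A space has \emph{few operators} if it satisfies (2), and \emph{very few operators} if the strictly singular part is always compact. The first space with few operators is due to Gowers and Maurey \cite{GM}, and the first with very few to Argyros and Haydon \cite{AH}. Tarbard \cite{T} showed that the two notions differ even among hereditarily indecomposable preduals of $\ell_1$. Much has since been learnt about the algebras that can be prescribed modulo the compact operators; see \cite{Mo,MP,LS}. These constructions use norms of Tsirelson type together with Maurey--Rosenthal coding, which is designed to destroy unconditionality. They do not produce subspaces of $L_p$.

The closest earlier results known to us are Ferenczi's uniformly convex hereditarily indecomposable space \cite{Fe}, the indecomposable and unconditionally saturated space of Argyros and Manoussakis \cite{AM}, and the rigid spaces of Kalton and Roberts \cite{KR}, which lie in $L_0$ and have trivial dual. To the best of our knowledge, no indecomposable subspace of $L_1$, or of any space with an unconditional basis, was known. Hereditary indecomposability is impossible here, since every infinite dimensional subspace of $L_1$ contains some $\ell_q$, by Aldous \cite{Al}.

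Our norm is given by an explicit formula, and there is no coding function. Fix $r\in(p,2)$. Roughly speaking, a vector whose coordinates have size $2^{-s/r}$ is measured in $\ell_r$ after an invertible matrix $g_s$ has been applied to it. Adding $2^t$ disjoint vectors and renormalising moves us from scale $s$ to scale $s+t$. An operator tested on a large disjoint family must therefore be bounded with respect to many of the $g_s$ at once. This forces it, on average, almost to commute with the matrices from which the $g_s$ are built. Among these matrices are two isometries with disjoint ranges, which double the size of the family. The larger family reaches more scales, where the estimates are sharper, and so the argument can be repeated. The errors are summable, and all that survives in the limit is a scalar.

Three older ideas enter. Weights that oscillate slowly and recurrently come from the Orlicz sequence spaces without complemented $\ell_q$ of Lindenstrauss and Tzafriri \cite[Section 4.c]{LT}. Twisting coordinates according to their size goes back to Kalton and Peck \cite{KPe}; we handle the twisting through the equivalence of the $J$- and $K$-methods of real interpolation \cite[Section 3.3]{BL}. Comparing averaged traces over larger and larger families is the method of Enflo \cite{E}, which Szankowski \cite{Sz} carried out for subspaces of $\ell_p$ with $p<2$.

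\section{The Basic Construction}

Let $\mathcal W$ be the set of finite words in the letters $0,1$, including the empty word, and let $\Gamma=\{0,1\}^3\times\mathcal W$. Thus
\[
c_{00}(\Gamma)=\K^2\otimes\K^2\otimes\K^2\otimes c_{00}(\mathcal W).
\]
By a \emph{matrix} we mean a $\Gamma\times\Gamma$ array which has finitely many non-zero entries in each row and column, and whose absolute row and column sums are bounded. We write $\|a\|$ for the least bound of these sums and $a\tp$ for the transpose. The norm is submultiplicative, and it dominates the operator norm on every $\ell_q(\Gamma)$. A matrix also acts on $\K^\Gamma$ and on $c_{00}(\Gamma)$.

For $\nu=1,2,3$ let $e^\nu_{ab}$ ($a,b\in\{0,1\}$) be the matrix units of the $\nu$th factor. On the last factor put
\[
\Lambda_ie_w=e_{iw},\qquad R_ie_w=e_{wi}\qquad(i=0,1).
\]
Let $\Theta_0,\Theta_1$ be the coordinate projections onto the words of even and odd length, and let $E$ be the coordinate projection onto the words whose length is a perfect square. The following $26$ matrices are idempotents:
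\[
e^\nu_{00},\quad e^\nu_{00}+e^\nu_{01},\quad e^\nu_{00}+e^\nu_{10},\qquad E,\qquad \Theta_i+A\Theta_i .
\]
Here $A$ runs over $\Lambda_0,\Lambda_1,R_0,R_1$ and their transposes. Each such $A$ changes the parity of the length, so $\Theta_iA\Theta_i=0$. We list these idempotents $\Pi$ and their complements $I-\Pi$ as $\Pi_1,\dots,\Pi_{52}$. Each acts on just one of the four factors and has norm at most $3$. Hence
\[
e^{t\Pi_i}=I+(e^t-1)\Pi_i,\qquad \|e^{t\Pi_i}\|\le e^{3|t|}\qquad(t\in\mathbb R).
\]
The algebra $\mathcal A$ generated by the $\Pi_i$ contains $E$, all the $e^\nu_{ab}$, and $\Lambda_i,R_i,\Lambda_i\tp,R_i\tp$.

\begin{assump}
We fix $1<p<r<2$, with conjugate exponents $p',r'$. We choose $\ve>0$ so small that
\[
\theta:=e^{8\ve}<\min\{2^{1/p-1/r},\,2^{1/r-1/2}\},
\]
and an integer $b\ge1/\ve$. Starting from $n_0=1$ we define, for $j\ge1$,
\[
b_j=b\,n_{j-1}^3,\qquad m_j=104\,b_j+1,\qquad n_j=m_jn_{j-1},\qquad \eta_j=\exp(-n_{j-1}^3).
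\]
\end{assump}

The letter $C$ will denote constants depending only on $p,r,\ve,b$, and may change from line to line. Note that $\theta<\sqrt2$ and $e^{-\ve b_j}\le\eta_j$. Since $104\,n_{j-1}^4\le n_j\le Cn_{j-1}^4$, we have
\begin{equation}\label{tail}
\sum_{l\ge j}n_{l+1}^7\eta_l\le C\eta_j^{1/2}.
\end{equation}

For $0\le k<m_j$ put
\[
d_j(k)=\min\{k,m_j-1-k\},\qquad \rho_j(k)=\dist(k,2b_j\mathbb Z),\qquad \xi_j(k)=\frac{k(m_j-1-k)}{m_j^3},
\]
and $D_j(k)=\exp\big(\xi_j(k)(e^1_{00}+e^2_{00}+e^3_{00})\big)$. Then $\|D_j(k)\|\le e^{1/m_j}$ and $\|D_j(k)^{-1}\|\le1$. Define
\begin{equation}\label{defa}
a_j(k)=e^{-4\ve d_j(k)}\,D_j(k)\,e^{-\ve\rho_j(k)\Pi_i}\qquad\text{when }2(i-1)b_j\le k\le2ib_j .
\end{equation}
There is no ambiguity at the endpoints, where $\rho_j$ vanishes. We have $a_j(0)=a_j(m_j-1)=I$.

The three factors in \eqref{defa} are used in different places. The last forces approximate commutation with $\Pi_i$ (Lemma \ref{comm}). The middle one distinguishes different values of $k$ (Lemma \ref{offdiag}). The scalar factor attracts suitable vectors towards $k=0$ and $k=m_j-1$ (Lemma \ref{conc}).

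For $0\le k\le m_j-2$, the \emph{increment} $h_j(k)=a_j(k+1)a_j(k)^{-1}$ has the form
\begin{equation}\label{incr}
h_j(k)=e^{\pm4\ve}D_j(k+1)\,e^{\pm\ve\Pi_i}D_j(k)^{-1}
\end{equation}
for some $i$. In particular $\|h_j(k)^{\pm1}\|\le\theta$.

\begin{defn}
Write $s\in\N_0$ as $s=\sum_{j\ge1}s_jn_{j-1}$ with \emph{digits} $0\le s_j<m_j$, and put
\[
g_s=a_1(s_1)\,a_2(s_2)\,a_3(s_3)\cdots .
\]
All but finitely many of the factors equal $I$.
\end{defn}

\begin{lem}\label{frames}
The following hold, with $j\ge1$ in (1) and $j\ge0$ otherwise.
\begin{enumerate}
\item $\|a_j(k)\|\le e^{1/m_j-\ve d_j(k)}$. If $c=(m_j-1)/2$, then $\|a_j(c)\|\,\|a_j(k)^{-1}\|\le e^{1/m_j}$ for all $k$.
\item If $n_j\mid s$ and $0\le t<n_j$, then $g_{s+t}=g_tg_s$.
\item If $n_j\mid s$, then $g_{s+n_j}g_s^{-1}=h_l(s_l)$, where $l$ is the least index greater than $j$ with $s_l\ne m_l-1$.
\item For all $s,s'$ we have $\|g_sg_{s'}^{-1}\|\le\theta^{|s-s'|}$ and $\|g_sg_{s'}^{-1}\|\le\theta^{2n_j+|s-s'|/n_j}$.
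\end{enumerate}
\end{lem}

\begin{proof}
The numbers $0$, $c$ and $m_j-1$ are multiples of $2b_j$. So $\rho_j(k)\le d_j(k)$ and $\rho_j(k)\le|k-c|=c-d_j(k)$, and (1) follows from \eqref{defa}. Part (2) is immediate from the definition. In (3), the digits in places strictly between $j$ and $l$ change from their largest value to $0$, and both values contribute the factor $I$.

The first estimate in (4) follows from (3) with $j=0$. For the second, write $s=\bar s+t$ and $s'=\bar s'+t'$, where $\bar s,\bar s'$ are multiples of $n_j$ and $0\le t,t'<n_j$. Then $g_sg_{s'}^{-1}=g_t(g_{\bar s}g_{\bar s'}^{-1})g_{t'}^{-1}$, and by (3) the middle factor is a product of at most $1+|s-s'|/n_j$ increments or their inverses.
\end{proof}

Let $\Omega=\N_0\times\Gamma$, with the measure $\mu$ that gives mass $2^{-s}$ to $(s,\gamma)$. We call $s$ the \emph{scale} of this point. For a function $F$ on $\Omega$ we write $F_s=F(s,\cdot)$, and $\|F\|_q$ for the norm in $L_q(\mu)$. For $A\subseteq\N_0$, the function $1_AF$ agrees with $F$ at scales in $A$ and vanishes elsewhere. Put
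\[
Y=L_p(\mu)+L_2(\mu),\qquad V=L_p(\mu)\cap L_2(\mu).
\]
Here $\|H\|_Y=\inf\{\|H'\|_p+\|H''\|_2:H=H'+H''\}$, and intersections carry the maximum norm. Both spaces are reflexive, and the unit vectors form a $1$-unconditional basis of each. The dual of $Y$ is $L_{p'}(\mu)\cap L_2(\mu)$ under the pairing $\langle\Phi,H\rangle=\int\Phi H\,d\mu$.

\begin{defn}
For $x\in\K^\Gamma$ define $Jx$ on $\Omega$ by $(Jx)_s=2^{s/r}g_sx$. We put
\[
\X=\{x\in\K^\Gamma:Jx\in Y\},\qquad \|x\|=\|Jx\|_Y .
\]
\end{defn}

Since $(Jx)_0=x$ and the $g_s$ have finite rows, $J\X$ is closed in $Y$. So $\X$ is a reflexive Banach space. Part (1) of Theorem \ref{main} comes from the following known fact.

\begin{prop}[Rosenthal \cite{R}]
$Y$ is isomorphic to a subspace of $L_p$.
\end{prop}

\begin{proof}
Take independent symmetric variables $\zeta_\omega$ ($\omega\in\Omega$) with values in $\{-1,0,1\}$ and $\mathbb P(\zeta_\omega\ne0)=\mu(\{\omega\})$. For finitely supported $H$ put $\widehat H=\sum H(\omega)\zeta_\omega$. The $L_p$ norm of $\widehat H$ is at most $\|H\|_p$, by symmetry and $p\le2$, and at most $\|H\|_2$, by orthogonality. It is therefore at most $\|H\|_Y$. Rosenthal's inequality \cite[Theorem 3]{R} says that $\|\widehat\Phi\|_{L_{p'}}\le C\max\{\|\Phi\|_{p'},\|\Phi\|_2\}$. Since $\mathbb E\,\widehat\Phi\widehat H=\langle\Phi,H\rangle$, duality gives $\|H\|_Y\le C\|\widehat H\|_{L_p}$.
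\end{proof}

We represent both vectors and functionals by functions on $\Omega$. For $F,\Phi\in c_{00}(\Omega)$ put
\[
QF=\sum_s2^{-s/r}g_s^{-1}F_s,\qquad Q'\Phi=\sum_s2^{-s/r'}g_s\tp\Phi_s .
\]
Regarded as a functional on $\X$, the finitely supported vector $Q'\Phi$ acts by $x\mapsto\langle\Phi,Jx\rangle$. Its norm is thus at most $\|\Phi\|_{Y^*}$. For $A\subseteq\N_0$ let $A^\circ=\{s\ge1:s\in A\text{ and }s-1\in A\}$.

\begin{lem}\label{rep}
$Q$ extends to a bounded operator from $V$ to $\X$. Given $x\in\X$ and $A\subseteq\N_0$, there is $F\in V$ with
\[
QF=x,\qquad\|F\|_V\le C\|x\|,\qquad\|1_{A^\circ}F\|_V\le C\|1_AJx\|_Y .
\]
\end{lem}

\begin{proof}
We have $(JQF)_s=\sum_{c\le s}2^{c/r}g_sg_{s-c}^{-1}F_{s-c}$. For a fixed integer $c$, the corresponding term is a function on $\Omega$ whose $L_q(\mu)$ norm is at most $2^{c(1/r-1/q)}\theta^{|c|}\|F\|_q$. Use $q=p$ when $c\ge0$ and $q=2$ when $c<0$. By the choice of $\theta$ the bounds are summable, so $\|QF\|\le C\|F\|_V$.

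Now let $x\in\X$. By splitting $1_AJx$ and its complementary part separately, write $Jx=H'+H''$ with
\[
\|H'\|_p+\|H''\|_2\le4\|x\|,\qquad \|1_AH'\|_p+\|1_AH''\|_2\le2\|1_AJx\|_Y .
\]
Put $F_0=H_0'$ and, for $s\ge1$,
\[
F_s=H'_s-2^{1/r}g_sg_{s-1}^{-1}H'_{s-1}=-H''_s+2^{1/r}g_sg_{s-1}^{-1}H''_{s-1}.
\]
The two expressions agree because $H'+H''=Jx$. The first controls the $L_p$ norms of $F$ and $1_{A^\circ}F$. The second, together with $\|F_0\|_{\ell_2}\le\|F_0\|_{\ell_p}$, controls their $L_2$ norms. Finally,
\[
\sum_{s\le t}2^{-s/r}g_s^{-1}F_s=2^{-t/r}g_t^{-1}H'_t=x-2^{-t/r}g_t^{-1}H''_t .
\]
The last term has $\ell_2$ norm at most $(2^{1/2-1/r}\theta)^t\|H''\|_2$, which tends to $0$. Hence $QF=x$.
\end{proof}

In particular $c_{00}(\Gamma)\subseteq\X$, so $\X$ is infinite dimensional.

A sequence of matrices acts on functions on $\Omega$ scale by scale, and a single matrix acts as a constant sequence. Let $G_t$ be the sequence $(g_{s+t}g_s^{-1})_{s\ge0}$. Let $U$ be the shift, given by $(UF)_{s+1}=F_s$ and $(UF)_0=0$. Then $\|UF\|_q^q=\frac12\|F\|_q^q$, and the definitions give
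\begin{equation}\label{shift}
QF=2^{t/r}\,Q(U^tG_tF),\qquad Q'\Phi=2^{t/r'}\,Q'\big(U^t(G_t^{-1})\tp\Phi\big).
\end{equation}

\section{Disjoint Families and Approximate Traces}

A \emph{tensor} is a finitely supported $\Omega\times\Omega$ array, that is, a finite sum of terms $F\Phi\tp$ with $F,\Phi\in c_{00}(\Omega)$. The scales of its non-zero rows and columns are its \emph{row scales} and \emph{column scales}. Tensors can be multiplied on either side by sequences of matrices, according to the rule $G(F\Phi\tp)G'=(GF)(G'^{\mathsf T}\Phi)\tp$.

\begin{defn}
Let $m\in\N_0$. An \emph{$m$-family} consists of pairs $(F_i,\Phi_i)$ in $c_{00}(\Omega)$, for $1\le i\le2^m$, such that for every set $K$ of indices and every choice of signs
\[
\Big\|\sum_{i\in K}\pm F_i\Big\|_q^q\le\#K\quad(q=p,2),\qquad
\Big\|\sum_{i\in K}\pm\Phi_i\Big\|_q^q\le\#K\quad(q=2,p').
\]
Its \emph{average} is the tensor $2^{-m}\sum_iF_i\Phi_i\tp$. We define $\|u\|_m$ to be the infimum of $\sum|c_k|$ over all finite representations $u=\sum c_ku_k$ in which each $u_k$ is the average of an $m$-family.
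\end{defn}

Zero pairs are allowed, so $\|u\|_m$ is finite. The basic example of an $m$-family has disjointly supported $F_i$ in the unit ball of $V$ and disjointly supported $\Phi_i$ in the unit ball of $Y^*$. We use two commuting operations on tensors:
\[
\tau u=\tfrac12\big(\Lambda_0u\Lambda_0\tp+\Lambda_1u\Lambda_1\tp\big),\qquad \sigma u=2\,UuU\tp .
\]
The operation $\sigma$ raises all scales by $1$ and commutes with multiplication by a single matrix.

\begin{lem}\label{norms}
For every tensor $u$ and every $m\ge0$:
\begin{enumerate}
\item $\|u\|_m\le\|u\|_{m+1}$;
\item $\|GuG'\|_m\le\alpha\alpha'\|u\|_m$ whenever the terms of $G$ at the row scales of $u$ have norm at most $\alpha$, and the terms of $G'$ at its column scales have norm at most $\alpha'$;
\item $\|\tau u\|_{m+1}\le\|u\|_m$;
\item $\|\sigma u\|_m\le\|u\|_{m+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), split an $(m+1)$-family into halves. For (2), replace the other terms of $G$ and $G'$ by $0$, and note that contractions map $m$-families to $m$-families. For (3), the matrices $\Lambda_0,\Lambda_1$ are isometries with disjointly supported ranges. So if $(F_i,\Phi_i)$ is an $m$-family, the pairs $(\Lambda_aF_i,\Lambda_a\Phi_i)$ with $a=0,1$ form an $(m+1)$-family.

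For (4), let $u$ be the average of an $(m+1)$-family. For each of the two signs, the pairs
\[
\big(U(F_{2i-1}\pm F_{2i}),\ U(\Phi_{2i-1}\pm\Phi_{2i})\big)\qquad(1\le i\le2^m)
\]
form an $m$-family. The mean of the two averages is $\sigma u$.
\end{proof}

Thus $\tau$ doubles the size of a family, while $\sigma$ gives up a factor of two in order to advance one scale. We use Lemma \ref{norms} repeatedly without further reference.

In this section and the next, $T$ is an operator on $\X$ with $\|T\|\le1$. Define a linear functional $B=B_T$ on tensors by
\[
B(F\Phi\tp)=(Q'\Phi)(TQF).
\]
By Lemma \ref{rep} and \eqref{shift},
\begin{equation}\label{Bbasic}
|B(u)|\le C\|u\|_0,\qquad B(u)=B\big(\sigma^t(G_tuG_t^{-1})\big)\quad(t\ge0).
\end{equation}
For $j\ge1$ let $\V_j$ be the space of tensors all of whose row and column scales are multiples of $n_j$. On $\V_j$ the functional $B$ behaves almost like a trace.

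\begin{lem}\label{comm}
For each $a\in\mathcal A$ there is a constant $C_a$ such that
\[
|B(au-ua)|\le C_a\,\eta_j\|u\|_{n_j}\qquad(j\ge1,\ u\in\V_j).
\]
One constant serves for all the increments $a=h_l(k)$.
\end{lem}

\begin{proof}
Let $\Pi=\Pi_i$, $k=(2i-1)b_j$ and $t=kn_{j-1}<n_j$. By Lemma \ref{frames}(2), at every multiple of $n_j$ the sequence $G_t$ equals $a_j(k)$. This matrix is a scalar multiple of $D_j(k)e^{-\ve b_j\Pi}$. For $v=\Pi u(I-\Pi)$ we therefore have
\[
G_tvG_t^{-1}=e^{-\ve b_j}D_j(k)\,v\,D_j(k)^{-1}.
\]
Now \eqref{Bbasic} gives $|B(v)|\le Ce^{-\ve b_j}\|v\|_t\le C\eta_j\|u\|_{n_j}$. The same holds with $I-\Pi$ in place of $\Pi$. Since $\Pi u-u\Pi=\Pi u(I-\Pi)-(I-\Pi)u\Pi$, the lemma holds for $a=\Pi$.

The estimate passes to linear combinations. It passes to products because
\[
aa'u-uaa'=\big(a(a'u)-(a'u)a\big)+\big(a'(ua)-(ua)a'\big).
\]
By \eqref{incr}, every increment is $e^{\pm4\ve}$ times a product of seven matrices of the form $I+c\Pi_i$ with $|c|\le1$. This gives the uniformity.
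\end{proof}

\begin{lem}\label{moves}
Let $u\in\V_j$.
\begin{enumerate}
\item For every $m\ge1$ we have $|B(\tau^mu)-B(u)|\le Cm\,\eta_j\|u\|_{n_j}$.
\item If $g_{s+n_j}g_s^{-1}$ is the same matrix for all row and column scales $s$ of $u$, then $|B(\sigma^{n_j}u)-B(u)|\le C\eta_j\|u\|_{2n_j}$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\Lambda_i\tp\Lambda_i=I$, we have
\[
\tau u-u=\tfrac12\sum_{i=0,1}\big(\Lambda_i(u\Lambda_i\tp)-(u\Lambda_i\tp)\Lambda_i\big).
\]
Apply Lemma \ref{comm} to this identity for $u,\tau u,\dots,\tau^{m-1}u$ to get (1).

In (2), the common matrix is an increment $h$, by Lemma \ref{frames}(3). Put $v=\sigma^{n_j}u$, so that $v\in\V_j$ and $\|v\|_{n_j}\le\|u\|_{2n_j}$. By \eqref{Bbasic} we have $B(u)=B(hvh^{-1})$. Since $hvh^{-1}-v=h(vh^{-1})-(vh^{-1})h$, Lemma \ref{comm} applies again.
\end{proof}

\begin{lem}\label{offdiag}
Let $u\in\V_j$. Suppose that the digit $s_{j+1}$ equals $k$ for every row scale $s$ of $u$, and equals $k'\ne k$ for every column scale. Then
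\[
|B(u)|\le Cm_{j+1}^3\eta_j\|u\|_{4n_j}.
\]
\end{lem}

\begin{proof}
Write $m=m_{j+1}$ and $\xi=\xi_{j+1}$. Choose $c\in\{0,1,2\}$ such that neither $k+c$ nor $k'+c$ is congruent to $-1$ modulo $m$. Replace $u$ by $\sigma^{cn_j}(G_{cn_j}uG_{cn_j}^{-1})$. This leaves $B(u)$ unchanged, and the new tensor has $\|\cdot\|_{2n_j}$ norm at most $\theta^4\|u\|_{4n_j}$. So we may assume that $k,k'\le m-2$, provided that we prove the estimate with $\|u\|_{2n_j}$ on the right.

The sequence $G_{n_j}$ now equals $h=h_{j+1}(k)$ at the row scales and $h'=h_{j+1}(k')$ at the column scales. By \eqref{incr}, each of $h,h'$ involves one idempotent $\Pi_i$. Choose $\nu\in\{1,2,3\}$ such that neither of these two idempotents acts on the $\nu$th factor. Let $\chi$ be $e^\nu_{01}$ or $e^\nu_{10}$. Then $h\chi=\alpha\chi h$ and $h'\chi=\alpha'\chi h'$, where, with a common sign depending on $\chi$,
\[
\log\alpha=\pm(\xi(k+1)-\xi(k))=\pm\frac{m-2-2k}{m^3},\qquad
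\log\alpha'=\pm\frac{m-2-2k'}{m^3}.
\]
Hence $\alpha,\alpha'\in[\frac12,2]$ and $|\alpha-\alpha'|\ge m^{-3}$.

Let $v\in\V_j$ satisfy the same conditions on its scales as $u$, and put $\tilde v=\sigma^{n_j}(hvh'^{-1})$. By \eqref{Bbasic},
\[
B(\chi v)=\alpha B(\chi\tilde v),\qquad B(v\chi)=\alpha'B(\tilde v\chi).
\]
By Lemma \ref{comm}, both $B(\chi v-v\chi)$ and $B(\chi\tilde v-\tilde v\chi)$ have modulus at most $C\eta_j\|v\|_{2n_j}$. The same is therefore true of $(\alpha-\alpha')B(\tilde v\chi)$, and so
\[
|B(v\chi)|\le Cm^3\eta_j\|v\|_{2n_j}.
\]
Apply this to the two terms of $u=(ue^\nu_{01})e^\nu_{10}+(ue^\nu_{10})e^\nu_{01}$.
\end{proof}

\section{Operators on the Space $\X$}

We now attach a scalar $\lambda(T)$ to $T$, and show that $B$ is very small on $\V_j$ when this scalar vanishes. The first step is to pass from $\V_j$ to $\V_{j+1}$.

\begin{lem}\label{lift}
For every $u\in\V_j$ there is $u'\in\V_{j+1}$ such that
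\[
\|u'\|_{4n_{j+1}}\le2m_{j+1}\|u\|_{4n_j},\qquad |B(u)-B(u')|\le Cn_{j+1}^5\eta_j\|u\|_{4n_j}.
\]
Each scale of $u'$ is the least multiple of $n_{j+1}$ strictly greater than some scale of $u$.
\end{lem}

\begin{proof}
Put $m=m_{j+1}$ and $M=\|u\|_{4n_j}$. Write $u=\sum_{k,k'}u^{kk'}$ according to the digit $s_{j+1}$ of the row and column scales. Each piece has $\|\cdot\|_{4n_j}$ norm at most $M$. By Lemma \ref{offdiag}, the pieces with $k\ne k'$ contribute at most $Cm^5\eta_jM$ to $B(u)$.

Fix $k$ and put $v=\tau^{5n_{j+1}}u^{kk}$. Then $\|v\|_{5n_{j+1}}\le M$, and Lemma \ref{moves}(1) gives
\[
|B(v)-B(u^{kk})|\le Cn_{j+1}\eta_jM .
\]
For $0\le i<m-1-k$, the sequence $G_{n_j}$ equals $h_{j+1}(k+i)$ at every scale of $\sigma^{in_j}v$, and $\|\sigma^{in_j}v\|_{2n_j}\le M$. By Lemma \ref{moves}(2), the tensor $w=\sigma^{(m-1-k)n_j}v$ satisfies $|B(w)-B(v)|\le Cm\eta_jM$.

For the last step, which involves a carry, we use the exact identity \eqref{Bbasic}. Put $u'_k=\sigma^{n_j}(G_{n_j}wG_{n_j}^{-1})$. Then $u_k'\in\V_{j+1}$, $B(u'_k)=B(w)$, and
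\[
\|u'_k\|_{4n_{j+1}}\le\theta^2\|v\|_{5n_{j+1}}\le2M .
\]
The tensor $u'=\sum_ku'_k$ has the required properties.
\end{proof}

For a finitely supported matrix $v$, let $[v]_s$ be the tensor whose only block is $2^sv$, placed at row and column scale $s$. Then $\sigma[v]_s=[v]_{s+1}$, $\tau[v]_s=[\tau v]_s$ and $B_I([v]_s)=\tr v$.

\begin{prop}\label{scalar}
There is a linear functional $T\mapsto\lambda(T)$ on $\mathcal L(\X)$, with $\lambda(I)=1$, such that for $\|T\|\le1$, $j\ge1$ and every finitely supported matrix $v$,
\[
\big|B([v]_{n_j})-\lambda(T)\tr v\big|\le C\,\big\|[v]_{n_j}\big\|_{4n_j}\sum_{l\ge j}n_{l+1}^2\eta_l .
\]
\end{prop}

\begin{proof}
Put $v_l=[\tau^{4n_l^2}v]_{n_l}$ and $M=\|[v]_{n_j}\|_{4n_j}$. For $l\ge j$ we have $v_l=\sigma^{n_l-n_j}\tau^{4n_l^2}[v]_{n_j}$, so $\|v_l\|_{n_l}\le M$. Lemma \ref{moves}(1) gives $|B([v]_{n_j})-B(v_j)|\le Cn_j^2\eta_jM$.

To pass from $v_l$ to $v_{l+1}$, first apply $\tau$ fewer than $4n_{l+1}^2$ times, and then apply $\sigma^{n_l}$ exactly $m_{l+1}-1$ times. In the second stage each tensor has a single scale and has $\|\cdot\|_{2n_l}$ norm at most $M$. Both parts of Lemma \ref{moves} apply, and
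\begin{equation}\label{cauchy}
|B(v_l)-B(v_{l+1})|\le Cn_{l+1}^2\eta_lM .
\end{equation}
Thus $\beta(v)=\lim_lB(v_l)$ exists and is linear in $v$ and in $T$. It remains to show that $\beta$ is a multiple of the trace.

Let $o=(0,0,0,\varnothing)\in\Gamma$, and let $\omega_l$ be the tensor $v_l$ corresponding to $v=e_oe_o\tp$. Then $\|\omega_l\|_{n_l}\le1$. Define
\[
\lambda(T)=\lim_lB_T(\omega_l).
\]
As $\tau$ preserves the trace, $\lambda(I)=1$.

For $\gamma=(\alpha_1,\alpha_2,\alpha_3,w)$ let $c_\gamma=e^1_{\alpha_10}e^2_{\alpha_20}e^3_{\alpha_30}R_w\in\mathcal A$, where $R_w$ appends the word $w$ on the right. This matrix commutes with $\Lambda_0$ and $\Lambda_1$, and $c_\gamma e_o=e_\gamma$. Let $\gamma'$ be another point of $\Gamma$, with word $w'$. By Lemma \ref{comm},
\[
\beta(e_\gamma e_{\gamma'}\tp)=\lim_lB(c_\gamma\omega_lc_{\gamma'}\tp)=\lim_lB(z_l),
\qquad z_l=c_{\gamma'}\tp c_\gamma\omega_l .
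\]
If $\gamma=\gamma'$ then $z_l=\omega_l$. If $\gamma\ne\gamma'$ and $|w|=|w'|$ then $z_l=0$. Suppose finally that $|w|\ne|w'|$. The non-zero columns of $z_l$ belong to words of length $4n_l^2$, which is a square. Its non-zero rows belong to words of length $4n_l^2+|w|-|w'|$, which is not a square when $l$ is large. Then $z_l=z_lE-Ez_l$, and $B(z_l)\to0$ by Lemma \ref{comm}. Hence $\beta(v)=\lambda(T)\tr v$.
\end{proof}

\begin{thm}\label{aligned}
If $\|T\|\le1$ and $\lambda(T)=0$, then $|B(u)|\le C\eta_j^{1/2}\|u\|_{4n_j}$ for all $j\ge1$ and $u\in\V_j$.
\end{thm}

\begin{proof}
Put $u_j=u$, and obtain $u_{l+1}\in\V_{l+1}$ from $u_l$ by Lemma \ref{lift}. Then $\|u_l\|_{4n_l}\le n_l^2\|u\|_{4n_j}$. If the scales of $u_l$ are at most $\kappa n_l$, then those of $u_{l+1}$ are positive and at most $(\lfloor\kappa/m_{l+1}\rfloor+1)n_{l+1}$. For some $L$, therefore, $u_L$ has no scale other than $n_L$, and so has the form $[v]_{n_L}$. Add the errors from Lemma \ref{lift} and apply Proposition \ref{scalar} to $u_L$. This gives
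\[
|B(u)|\le C\|u\|_{4n_j}\sum_{l\ge j}n_{l+1}^7\eta_l ,
\]
and \eqref{tail} completes the proof.
\end{proof}

The estimate is strong enough to allow scales that are merely close to multiples of $n_j$. Put $w_j=17n_{j-1}^2+1$ and
\[
N_j=\{s\in\N_0:\dist(s,n_j\N_0)\le w_j\}.
\]

\begin{cor}\label{window}
There are numbers $\delta_j\to0$ with the following property. Let $\|T\|\le1$ and $\lambda(T)=0$, and let $u$ be the average of a $4n_j$-family of functions supported on $N_j\times\Gamma$. Then $|B(u)|\le\delta_j$.
\end{cor}

\begin{proof}
For $s\in N_j$ let $\bar s$ be the nearest multiple of $n_j$. For functions supported on $N_j\times\Gamma$ define
\[
(PF)_t=\sum_{\bar s=t}2^{(t-s)/r}g_tg_s^{-1}F_s,\qquad
(P'\Phi)_t=\sum_{\bar s=t}2^{(t-s)/r'}(g_sg_t^{-1})\tp\Phi_s .
\]
Then $QPF=QF$ and $Q'P'\Phi=Q'\Phi$. The part of $P$ or $P'$ with a fixed value $c$ of $\bar s-s$ has norm at most $(2\theta)^{|c|}\le3^{|c|}$ on each $L_q(\mu)$. So both operators have norm at most $3^{w_j+1}$.

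Applying $P$ and $P'$ to the family gives a tensor $\tilde u\in\V_j$ with $B(\tilde u)=B(u)$ and $\|\tilde u\|_{4n_j}\le9^{w_j+1}$. By Theorem \ref{aligned} we may take $\delta_j=C\,9^{w_j+1}\exp(-n_{j-1}^3/2)$, which tends to $0$.
\end{proof}

\section{Strict Singularity of $T-\lambda(T)I$}

We shall show that every infinite dimensional subspace contains vectors which live almost entirely on $N_j$, and whose images under $T$ do so too. We begin with two gliding hump arguments.

\begin{lem}\label{hump}
Let $(x_i)$ be a weakly null sequence in $\X$ and let $A\subseteq\N_0$.
\begin{enumerate}
\item Suppose that $\limsup_i\|1_AJx_i\|_Y>\alpha>0$. After passing to a subsequence, there are disjointly supported $\Phi_i\in c_{00}(A\times\Gamma)$ in the unit ball of $Y^*$ such that $\langle\Phi_i,Jx_i\rangle>\alpha$, and $|\langle\Phi_i,Jx_k\rangle|\le2^{-\max\{i,k\}}$ for $i\ne k$.
\item Suppose that $\limsup_i\|x_i\|\le1$ and $\limsup_i\|1_AJx_i\|_Y\le\kappa$. After passing to a subsequence, there are disjointly supported $F_i\in c_{00}(\Omega)$, vanishing on $A^\circ\times\Gamma$, such that $\|F_i\|_V\le C$ and $\limsup_i\|x_i-QF_i\|\le C\kappa$.
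\end{enumerate}
\end{lem}

\begin{proof}
For (1) we choose the terms recursively. Take a finite set $\Omega_0$ which contains the supports of the earlier $\Phi_k$ and off which the earlier $Jx_k$ are small. Choose the next $x_i$ so that $Jx_i$ is small on $\Omega_0$ and $\|1_AJx_i\|_Y$ is near the upper limit. Then choose $\Phi_i$ supported off $\Omega_0$ and almost norming $1_AJx_i$.

For (2), let $\tilde F_i$ be given by Lemma \ref{rep}. As $V$ is reflexive, we may assume that $\tilde F_i\to F$ weakly. Then $QF=0$ and $\|1_{A^\circ}F\|_V\le C\kappa$. The restrictions of $\tilde F_i-F$ to the scales outside $A^\circ$ form a weakly null sequence. A subsequence of these differs by a norm null sequence from a disjoint sequence $(F_i)$ of finitely supported functions of the required kind.
\end{proof}

For a weakly null sequence $x=(x_i)$ and $t\in\N_0$, define
\[
\nu_x(t)=\lim_{k\to\infty}\ \sup\Big\{2^{-t/r}\Big\|\sum_{i\in K}x_i\Big\|:K\subseteq[k,\infty),\ \#K=2^t\Big\}.
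\]

\begin{lem}\label{select}
Let $Z$ be an infinite dimensional closed subspace of $\X$ and let $j\ge1$. Then $Z$ contains a weakly null sequence $y=(y_i)$ with $\|y_i\|\to1$ and $\nu_y(t)\le2$ for $0\le t\le n_j$.
\end{lem}

\begin{proof}
By reflexivity, $Z$ contains a normalised weakly null sequence $x$. By Lemma \ref{hump}(2) with $A=\varnothing$, we may assume that $\|x_i-QF_i\|\to0$, where the $F_i$ are disjointly supported and $\|F_i\|_V\le C$. If $\#K=2^t$ then $\|U^t\sum_{i\in K}F_i\|_V\le C$. Hence \eqref{shift} and Lemma \ref{frames}(4) give
\begin{equation}\label{upper}
\nu_x(t)\le C\sup_s\|g_{s+t}g_s^{-1}\|\le C\theta^{2n_j+t/n_j}.
\end{equation}
Since $\theta<2$, the quantity $2^{-t/n_j}\nu_x(t)$ tends to $0$, and so attains its maximum at some $t_0$. As $\nu_x(0)=1$, we have $\nu_x(t_0)\ge1$.

Choose successive sets $K_1<K_2<\cdots$ of size $2^{t_0}$ such that the vectors
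\[
y_i=\nu_x(t_0)^{-1}\,2^{-t_0/r}\sum_{k\in K_i}x_k
\]
have norms tending to $1$. They are weakly null, and $\nu_y(t)\le\nu_x(t_0+t)/\nu_x(t_0)\le2^{t/n_j}$.
\end{proof}

\begin{lem}\label{conc}
Let $y=(y_i)$ be weakly null, with $\nu_y(t)\le2$ for $0\le t\le n_j$. Put $A_j=\{s:d_j(s_j)\ge17n_{j-1}\}$. Then
\[
\limsup_i\|1_{A_j}Jy_i\|_Y\le Ce^{-\ve n_{j-1}}.
\]
\end{lem}

\begin{proof}
We claim that for every weakly null sequence $y$, every $t$ and every non-empty $A\subseteq\N_0$,
\begin{equation}\label{lower}
\limsup_i\|1_AJy_i\|_Y\le\nu_y(t)\,\sup_{s\in A}\|g_sg_{s+t}^{-1}\| .
\end{equation}
Let $\kappa$ be the supremum on the right. Take a positive $\alpha$ smaller than the left side, and choose $\Phi_i$ by Lemma \ref{hump}(1). If $\#K=2^t$, then \eqref{shift} shows that the functional $\phi=\sum_{i\in K}Q'\Phi_i$ has norm at most $2^{t/r'}\kappa$. On the other hand, $|\phi(\sum_{i\in K}y_i)|\ge2^t\alpha-o(1)$ as $\min K\to\infty$. Hence $\alpha\le\kappa\nu_y(t)$, which proves \eqref{lower}.

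Apply this with $A=\{s:s_j=k\}$ and $t=(m_j-1-k)n_{j-1}$. For $s\in A$, adding $t$ changes the digit $s_j$ to $m_j-1$ and leaves the other digits alone. If $s'$ is the remainder of $s$ modulo $n_{j-1}$, then $g_sg_{s+t}^{-1}=g_{s'}a_j(k)g_{s'}^{-1}$. By Lemma \ref{frames},
\[
\limsup_i\|1_AJy_i\|_Y\le2\,\theta^{2n_{j-1}}\|a_j(k)\|\le Ce^{16\ve n_{j-1}-\ve d_j(k)} .
\]
Now sum over those $k$ for which $d_j(k)\ge17n_{j-1}$.
\end{proof}

\begin{thm}\label{few}
For every $T\in\mathcal L(\X)$, the operator $T-\lambda(T)I$ is strictly singular.
\end{thm}

\begin{proof}
By linearity we may assume that $\lambda(T)=0$ and $\|T\|\le1$. Suppose that $\|Tz\|\ge\delta\|z\|$ on an infinite dimensional closed subspace $Z$, where $\delta>0$. Take $j$ large in terms of $\delta$, and let $y=(y_i)$ be given by Lemma \ref{select}. The sequence $(Ty_i)$ is also weakly null and satisfies the same bounds on $\nu$. So Lemma \ref{conc} applies to both sequences.

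Every scale outside $A_j$ is within distance $17n_{j-1}^2$ of a multiple of $n_j$. Hence every scale outside $N_j$ belongs to $A_j^\circ$. For large $j$ it follows that
\[
\liminf_i\|1_{N_j}JTy_i\|_Y>\delta/2 .
\]
Apply Lemma \ref{hump}(1) to $(Ty_i)$ with $A=N_j$, and then Lemma \ref{hump}(2) to the corresponding subsequence of $(y_i)$ with $A=A_j$. We obtain disjoint sequences $(\Phi_i)$ and $(F_i)$, supported on $N_j\times\Gamma$, such that $\|\Phi_i\|_{Y^*}\le1$, $\|F_i\|_V\le C$, and
\[
\langle\Phi_i,JTy_i\rangle>\delta/2,\qquad \limsup_i\|y_i-QF_i\|\le Ce^{-\ve n_{j-1}} .
\]
When $j$ is large, this gives $\operatorname{Re}B(F_i\Phi_i\tp)\ge\delta/4$ for all large $i$. Any $2^{4n_j}$ of the pairs $(F_i/C,\Phi_i)$ form a $4n_j$-family. Corollary \ref{window} now yields $\delta/4\le C\delta_j$, which is false for large $j$.
\end{proof}

\section{Indecomposability and a Non-compact Operator}

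We have proved parts (1) and (2) of Theorem \ref{main}. Part (3) follows in the usual way. We use the facts that the strictly singular operators form an ideal, and that $\lambda I+S$ is Fredholm of index $0$ when $S$ is strictly singular and $\lambda\ne0$ \cite[Section 2.c]{LT}.

\begin{prop}
$\X$ is indecomposable, and is not isomorphic to a proper subspace of itself.
\end{prop}

\begin{proof}
If $P$ is a projection then $\lambda(P)^2=\lambda(P)$, because $I$ is not strictly singular. So either $P$ or $I-P$ is a strictly singular projection, and has finite rank. If $T$ is an isomorphic embedding of $\X$ into itself then $\lambda(T)\ne0$. So $T$ is injective and has index $0$, and is therefore onto.
\end{proof}

For part (4) we use the scales at which the scalar factors in \eqref{defa} are largest and smallest.

\begin{prop}
There is a strictly singular, non-compact operator on $\X$.
\end{prop}

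\begin{proof}
For $i\ge1$ put $s^+(i)=n_i$ and $s^-(i)=(n_i-1)/2$. The digits of $s^-(i)$ are $(m_j-1)/2$ for $j\le i$, and are zero after that. Since $\sum1/m_j<\infty$, Lemma \ref{frames}(1) and (2) give
\begin{equation}\label{peak}
\|g_{s^+(i)+t}\,g_{s^+(i)}^{-1}\|\le C,\qquad\|g_{s^-(i)}\,g_{s^-(i)+t}^{-1}\|\le C\qquad(0\le t\le i).
\end{equation}
Let $F_i$ be the indicator of $2^{s^+(i)}$ points at scale $s^+(i)$, and let $\Phi_i$ be the indicator of $2^{s^-(i)}$ points at scale $s^-(i)$. These functions have norm $1$ in every $L_q(\mu)$. Put
\[
z_i=QF_i,\qquad x_i=Q\Phi_i,\qquad\phi_i=Q'\Phi_i .
\]
The sequences $(z_i)$ and $(x_i)$ are weakly null. We have $\|z_i\|\ge\langle F_i,Jz_i\rangle=1$ and $\phi_i(x_i)=1$.

Let $(c_i)$ be finitely supported with $\sum|c_i|^r\le1$. Let $t_i$ be the largest integer in $[0,i]$ with $|c_i|\le2^{-t_i/r}$. Then $2^{-t_i}\le\max\{2|c_i|^r,2^{-i}\}$, so $\sum2^{-t_i}\le3$. By \eqref{shift},
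\[
\sum_ic_iz_i=Q\Big(\sum_ic_i2^{t_i/r}\,U^{t_i}G_{t_i}F_i\Big).
\]
The summands on the right live at different scales. By \eqref{peak}, the $q$th power of the $L_q(\mu)$ norm of the $i$th summand is at most $C2^{-t_i}$ for $q=p,2$. Thus $\|\sum c_iz_i\|\le C$. The second halves of \eqref{shift} and \eqref{peak} show in the same way that $\|\sum c_i\phi_i\|\le C$ whenever $\sum|c_i|^{r'}\le1$.

Pass to a subsequence along which $(z_i)$ is basic, and define $Sx=\sum_i\phi_i(x)z_i$. By the two estimates, $S$ is bounded and factors through $\ell_r$. Since $(z_i)$ is basic and $\phi_i(x_i)=1$, the norms $\|Sx_i\|$ are bounded away from $0$. So $S$ is not compact.

If $\lambda(S)\ne0$, then $S$ is Fredholm, and a subspace of finite codimension in $\X$ embeds into $\ell_r$. Every infinite dimensional subspace of $\ell_r$ is decomposable \cite[Proposition 2.a.2]{LT}, so $\X$ would be decomposable. Hence $\lambda(S)=0$ and $S$ is strictly singular.
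\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Concluding Remarks}

\subsection{The approximation property}
The scalar $\lambda(T)$ is a limit of averaged traces, as in Enflo's argument, and this has the usual consequence.

\begin{prop}
$\X$ fails the compact approximation property.
\end{prop}

\begin{proof}
The functional $T\mapsto B_T(\omega_l)$ is given by an element $\pi_l$ of $\X\otimes\X^*$. Since $\X$ is reflexive, $\mathcal L(\X)$ is the dual of the projective tensor product of $\X$ and $\X^*$. By \eqref{cauchy}, the sequence $(\pi_l)$ converges in that product. Hence $\lambda$ is continuous for the topology of uniform convergence on compact sets \cite[Proposition 1.e.3]{LT}. We have $\lambda(I)=1$, while $\lambda$ vanishes on the compact operators by Theorem \ref{few}.
\end{proof}

\subsection{Further examples}
The estimates \eqref{upper} and \eqref{lower}, together with Lemma \ref{frames}(4) for all $j$, show that every seminormalised weakly null sequence in $\X$ has a subsequence $x$ with $\nu_x(t)^{1/t}\to1$, and that the same then holds for all further subsequences. So the exponent $r$ can be recovered from any infinite dimensional subspace of $\X$, up to isomorphism. As $r$ varies in $(p,2)$ we obtain a continuum of pairwise totally incomparable subspaces of $L_p$ with few operators. By duality, $L_q$ has an infinite dimensional indecomposable quotient for every $2<q<\infty$.

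\subsection{Very few operators}
We do not know whether an infinite dimensional subspace of $L_p$, with $1\le p<2$, can have very few operators. The non-compact operator of Section 6 arises from the same recurrence of the $g_s$ that drives the proof of Theorem \ref{few}, so a positive answer would seem to need a different construction.

\end{document}
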